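\documentclass[aps,prx,onecolumn,groupedaddress]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Bose-Einstein condensation in three-dimensional Bose-Fermi mixtures\\ beyond the zero-frequency approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bose-Einstein condensation is proved for the Bose-Fermi Hubbard model in the thermodynamic limit, in continuous imaginary time and with all Matsubara modes retained.
The proof applies at large boson filling and at temperatures well above the fermion hopping energy.
The boson-fermion coupling need not be weak, and the fermions may be repulsive or spin imbalanced.
We bound the quantum boson propagator from below, uniformly in distance and volume, by the propagator of the zero-frequency model with a slightly smaller hopping.
The quantum mixture therefore condenses throughout the interior of the superfluid phase of that model.
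When the boson-fermion attraction is increased with all other parameters fixed, the transition temperature grows in proportion to it.
\end{abstract}

\maketitle

\section{Introduction}

Ultracold bosons and fermions can be loaded together into a three-dimensional optical lattice, where the fermions visibly change the phase coherence of the bosons \cite{Gunter,Best,Sugawa}.
The basic theoretical questions are when the bosons of such a mixture condense, and how the transition depends on the interspecies coupling.

These questions are difficult outside one dimension.
Auxiliary-field simulations have a sign or phase problem \cite{Rubenstein}, and mean-field and dynamical mean-field phase diagrams are approximate \cite{Anders,Bukov}.
Yamamoto and Hatsuda \cite{YH} obtained a positive weight in three dimensions by keeping only the zero Matsubara mode of the boson field.
Their simulations on a $10^3$ lattice showed a superfluid region that grows with the boson-fermion attraction.
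The other Matsubara modes, the continuum limit in time, the large-volume limit and a bare fermion-fermion interaction were left open.

The rigorous results closest to this problem concern bosons alone.
Reflection positivity gives condensation of hard-core bosons at half filling \cite{DLS,KLS}.
Condensation of the dilute hard-sphere gas at positive temperature is the subject of a recent preprint \cite{OpenAI}.
Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS} proved that the lattice Bose gas converges to a classical field theory, and for small interactions they also treated infinite volume.
Such convergence does not imply long-range order, which requires an estimate that is uniform in the distance.
We know of no published proof of condensation for an interacting lattice Bose-Fermi mixture in the thermodynamic limit.

In this paper, we prove such a uniform estimate for the full quantum mixture.
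Near the classical-field limit, it turns superfluidity of the zero-frequency model into superfluidity of the quantum model.
It also establishes the enhancement by attraction reported in Ref.~\cite{YH}, for strong attraction and without that approximation.
The proof confines the quantum corrections to a sparse random set of sites and removes them with Ginibre's inequality \cite{Ginibre}.
Several of its tools are standard.
The random marking follows Edwards and Sokal \cite{ES}, and auxiliary independent randomness is used to obtain stochastic domination as in Ref.~\cite{LSS}.
The last step is an Aizenman-Grimmett interpolation \cite{AG}; for related comparisons in diluted XY models see Refs.~\cite{DG,Pei}.

In Sec.~II, we define the model and derive a world-line representation with positive weights.
In Sec.~III, we state and prove the comparison theorem and obtain the transition temperature.
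Section~IV summarizes the results and their limitations.

\section{Formulation}

We work on the periodic lattice $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with even $L\ge4$.
The Hamiltonian is $H=H_B+H_F+U_{BF}\sum_x n_xf_x$, with
\begin{align}
H_B&=-t_B\sum_{\langle xy\rangle}(b_x^\dagger b_y+b_y^\dagger b_x)+\sum_x\big[U_{BB}\,n_x(n_x-1)-\mu_Bn_x\big],\\
H_F&=-t_F\sum_{\langle xy\rangle,\sigma}(c_{x\sigma}^\dagger c_{y\sigma}+c_{y\sigma}^\dagger c_{x\sigma})+\sum_x\big[U_{FF}f_{x\uparrow}f_{x\downarrow}-\mu_\uparrow f_{x\uparrow}-\mu_\downarrow f_{x\downarrow}\big].
\end{align}
Here $n_x=b_x^\dagger b_x$, $f_{x\sigma}=c_{x\sigma}^\dagger c_{x\sigma}$ and $f_x=f_{x\uparrow}+f_{x\downarrow}$.
We assume $t_B,U_{BB}>0$. The other parameters are arbitrary real numbers, and the boson occupation is not truncated.
Reference~\cite{YH} treats $d=3$, $U_{FF}=0$ and $\mu_\uparrow=\mu_\downarrow$.
At temperature $T=1/\beta$, the condensate density is
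\begin{equation}
n_0=\liminf_{L\to\infty}|\Lambda|^{-2}\sum_{x\ne y}\langle b_x^\dagger b_y\rangle .
\end{equation}

It is useful to count fermions for repulsive coupling and holes for attractive coupling.
Put $\tilde f_x=f_x$ if $U_{BF}\ge0$ and $\tilde f_x=2-f_x$ otherwise.
With $U_-=\max(-U_{BF},0)$,
\begin{equation}
U_{BF}\,n_xf_x=|U_{BF}|\,n_x\tilde f_x-2U_-n_x ,
\label{eq:hole}
\end{equation}
and the first term is nonnegative.
For each of the four fermion states $s$ of a site, let $v_s$ be $\beta$ times its on-site energy, measured from the state with $\tilde f=0$.
Define $E=\max_s|v_s|$ and $z(w)=\sum_s e^{-v_s-w\tilde f(s)}$.
Then $1\le z(w)\le4e^E$ for $w\ge0$.

\subsection{The classical-field limit}

Let $h>0$ be a small parameter, which plays the role of the inverse number of bosons per site. Set
\begin{equation}
\kappa_h=\frac{\beta t_B}{h},\quad
u=\frac{\beta U_{BB}}{h^2},\quad
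a=\frac{\beta(\mu_B+U_{BB}+2U_-)}{h},\quad
g=\frac{\beta|U_{BF}|}{h},\quad
F_h(\rho)=e^{-u\rho^2+a\rho}z(g\rho).
\end{equation}
We consider sequences of parameters along which $h\to0$, $\kappa_h\to\kappa<\infty$, $\beta t_F\to0$ and $E$ stays bounded.
They are of two types, and each type defines a probability measure $\lambda$ on $[0,\infty)$.

\begin{itemize}
\item[(A)] The numbers $u,a,g,v_s$ have finite limits, and the limit of $u$ is positive. Then $F_h\to F$, and we take $d\lambda\propto F(\rho)\,d\rho$.
\item[(B)] We have $h=1/\bar n$ with $\bar n=(\mu_B+U_{BB}+2U_-)/(2U_{BB})$, so that $a=2u$. Moreover $u\to\infty$ and $\beta U_{BB}\to0$, while $U_{BF}$ is unrestricted. We take $\lambda=\delta_1$.
\end{itemize}

For $\kappa>0$, the condition $\beta t_F\to0$ is automatic when $t_F/t_B$ is bounded.
The word ``eventually'' will mean ``from some point of the sequence onward, independently of $L$ and of the sites involved.''
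The letter $K$ denotes constants that depend only on $d$, $\kappa$ and the uniform bounds on the sequence.

Let $\Phi_x\in\mathbb C$ have a uniform phase, and let $\rho_x=|\Phi_x|^2$ have law $\lambda$.
We write $d\lambda(\Phi_x)$ for this measure and $M_k=\int\rho^kd\lambda$ for its moments.
The \emph{static model} has weight
\begin{equation}
\exp\Big(\sum_{\langle xy\rangle}J_{xy}O_{xy}\Big)\prod_xd\lambda(\Phi_x),\qquad O_{xy}=2\,{\rm Re}\,\Phi_x^*\Phi_y .
\label{eq:static}
\end{equation}
Its propagator $\langle\Phi_x^*\Phi_y\rangle$ for $J\equiv\kappa$ is denoted by $G_\kappa(x,y)$.
In case (A), this is the zero-frequency model of Ref.~\cite{YH} in continuous time, after rescaling the field by $\sqrt h$ and letting $\beta t_F\to0$.
The boson-fermion coupling enters it to all orders through $z$.
In case (B), it is the XY model.

We use Ginibre's theorem \cite{Ginibre} in the following form.
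Let $\mathcal C$ be the convex cone generated by the functions $\cos(\sum_xq_x\arg\Phi_x)\prod_xr_x(\rho_x)$, with $q_x\in\mathbb Z$ and $r_x$ nonnegative and nondecreasing.
For $O_1,\dots,O_n\in\mathcal C$ and any choice of signs,
\begin{equation}
\int\prod_i\big[O_i(\Phi)\pm O_i(\Phi')\big]\prod_xd\lambda(\Phi_x)\,d\lambda(\Phi_x')\ge0 .
\label{eq:ginibre}
\end{equation}
For $J\ge0$, it follows that members of $\mathcal C$ are positively correlated and that their expectations increase with each $J_{xy}$.

\subsection{World-line weights}

Rescale imaginary time to $[0,1]$ and expand in $t_B$.
For a given boson history $n_x(\tau)$, the fermions contribute a time-ordered trace $W[n]$.
By Eq.~(\ref{eq:hole}), they feel the nonnegative potential $gh\,n_x(\tau)\tilde f_x$.
Write $\bar\rho_x=h\int_0^1n_x(\tau)\,d\tau$.

\medskip\noindent\textbf{Lemma 1.}
\emph{There is $\eta_0(d)>0$ with the following property. If $\eta=16e^{2E}(e^{2\beta|t_F|}-1)\le\eta_0$, then for every $U_{BF}$ and every boson history
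\begin{equation}
W[n]={\rm const}\times\prod_xz(g\bar\rho_x)\prod_X\big(1+\psi_X[n]\big),\qquad 0\le\psi_X\le4\xi^{|X|},
\label{eq:W}
\end{equation}
where $\xi=O(\sqrt\eta)$ and the constant is positive. The product runs over connected sets $X$. The function $\psi_X$ depends only on the history in $X$ and is invariant under $\tau\to1-\tau$.}

\medskip\noindent\emph{Proof.}
Expand in $t_F$, and group the bonds that carry fermion hops into connected sets $\gamma$ with vertex sets $V(\gamma)$.
The hopping terms are even in the fermion operators, so the trace factorizes:
\[
W=\prod_xz(g\bar\rho_x)\sum_{\{\gamma\}\ \text{vertex disjoint}}\ \prod_\gamma\zeta(\gamma).
\]
The potential is nonnegative, so the norms of the diagonal propagators at one site multiply to at most $e^E$.
The hopping term of one bond has norm at most $2\beta|t_F|$, and $z\ge1$. Hence
\[
|\zeta(\gamma)|\le(4e^E)^{|V(\gamma)|}(e^{2\beta|t_F|}-1)^{|\gamma|}\le\eta^{|\gamma|}.
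\]
All matrices involved are real and symmetric, so $\zeta(\gamma)$ is real and invariant under time reversal.

The Koteck\'y-Preiss theorem \cite{KP} applies when $\sum_{\gamma:\,x\in V(\gamma)}|\zeta(\gamma)|e^{(1+b)|V(\gamma)|}\le1$ for all $x$.
It expresses the polymer sum as $\exp\sum_X\varphi_X$, where $\varphi_X$ is the real sum of the cluster terms with support $X$, $|X|\ge2$, and $|\varphi_X|\le2e^{-b|X|}$.
For small $\eta$, the hypothesis holds with $e^{-b}=O(\sqrt\eta)$.
Thus $|\varphi_X|\le\xi^{|X|}$ with $\xi=O(\sqrt\eta)\le1/2$.
Set $\psi_X=\exp(\varphi_X+\xi^{|X|})-1$. $\square$

\medskip
In particular, every boson history has positive weight once the fermions are traced out, even for repulsive or spin-imbalanced fermions.

A boson history is specified by the number $m_\ell$ of hops along each directed bond $\ell$, by the hop times, and by the minima $N_x=\min_\tau n_x(\tau)\ge0$.
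We write $n_x=N_x+j_x$, where $j_x$ is a periodic step function with minimum zero, and let $k_x$ be its number of upward steps.
A periodic path crosses each level equally often in both directions.
The square roots in the hopping matrix elements at a site therefore multiply to $\prod_{\rm up}n_x(\tau^+)$.

Let $P_m$ be the law of $m$ independent uniform times in $[0,1]$.
After dropping a constant, the partition function is
\begin{equation}
Z=\sum_m\prod_\ell\frac{\kappa_h^{m_\ell}}{m_\ell!}\int\prod_\ell dP_{m_\ell}\sum_N\prod_xs(n_x)\prod_X(1+\psi_X).
\label{eq:Z}
\end{equation}
The sum is over $m$ with equal inflow and outflow at every site, and
\begin{equation}
s(n)=c_h\,e^{-\beta U_{BB}{\rm Var}(n)}F_h(\bar\rho)\prod_{\rm up}h\,n(\tau^+),\qquad c_h=h\Big/\int_0^\infty F_h\,d\rho .
\end{equation}
Here ${\rm Var}(n)$ is the variance of $n(\tau)$ over time.
For $x\ne y$, the quantity $hZ\langle b_x^\dagger b_y\rangle$ is the same sum with an extra upward step at $x$ and an extra downward step at $y$, both at $\tau=0$.
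All terms are nonnegative, so the sums may be rearranged freely.

Define the site weight $S(j)=\sum_{N\ge0}s(N+j)$.

\medskip\noindent\textbf{Lemma 2.}
\emph{Let $j$ have $k$ upward steps, and use the convention $0^0=1$.
\begin{itemize}
\item[(a)] Eventually $S(j)\le\bar S_k:=K_1^{k+1}\big[k^{k/2}+(hk)^k\big]$ for all $j$, with a fixed constant $K_1$.
\item[(b)] For fixed $k$, $S(j)\to M_k$ uniformly in $j$.
\item[(c)] Given $A'>0$ and $0<\theta<1$, eventually $S(j)\ge\theta^{k+1}M_k$ for all $k$ and all $j$ with $\max j\le A'$.
\end{itemize}}

\noindent\emph{Proof.}
As $N$ varies, ${\rm Var}(n)$ is fixed, and $\bar\rho$ runs through the points of a lattice $\omega+h\mathbb Z$ that satisfy $\bar\rho\ge h\int j$.
Consider the measures
\[
\lambda_{h,\omega}=c_h\sum_{\rho\in\omega+h\mathbb Z,\ \rho\ge0}F_h(\rho)\,\delta_\rho .
\]
They converge weakly to $\lambda$, uniformly in $\omega$, and satisfy $\int e^{c\rho^2}d\lambda_{h,\omega}\le K$ for some $c>0$.
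In case (A), this is the convergence of Riemann sums.
In case (B), $F_h\propto e^{-u(\rho-1)^2}z(g\rho)$.
The width $u^{-1/2}$ is much larger than $h$, because $h^2u=\beta U_{BB}\to0$.
The factor $z(g\rho)$ lies in $[1,4e^E]$ and has derivative at most $K/\rho$ in modulus, whatever $g$ is, so it is asymptotically constant across the peak.

Since $|hn(\tau)-\bar\rho|\le hk$ and ${\rm Var}(n)\le k^2$, parts (a) and (b) follow. For (c), we have
\[
S(j)\ge e^{-\beta U_{BB}A'^2}\int_{\rho\ge hA'}(\rho-hA')^k\,d\lambda_{h,\omega}.
\]
In case (B), the mass of $\{\rho-hA'\ge\theta\}$ tends to one, which proves the claim.

In case (A), we have $F_h(\rho')\ge e^{-o(1)(1+\rho^2)}F(\rho)$ whenever $0\le\rho'-\rho\le h(A'+1)$.
Compare each lattice point $\rho'$ with the integral over $[\rho'-hA'-h,\rho'-hA']\cap[0,\infty)$, and then apply Jensen's inequality. This gives
\[
S(j)\ge\int\rho^ke^{-o(1)(1+\rho^2)}d\lambda\ge M_k\exp\big[-o(1)(1+M_{k+2}/M_k)\big],
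\]
with $o(1)$ independent of $k$.
Since $z$ is nonincreasing, integration by parts gives, for the limiting $u$ and $a$,
\[
(k+1)M_k\ge2uM_{k+2}-aM_{k+1}\ge uM_{k+2}-\frac{a^2}{4u}M_k .
\]
Thus $M_{k+2}/M_k\le K(k+1)$, and (c) follows. $\square$

\section{Analytic results}

\noindent\textbf{Theorem.}
\emph{Consider a sequence of type (A) or (B).
\begin{itemize}
\item[(i)] If $0<\epsilon<\min(\kappa,1)$, then eventually, for all $L$ and all $x\ne y$,
\begin{equation}
h\langle b_x^\dagger b_y\rangle\ \ge\ (1-\epsilon)\,G_{\kappa-\epsilon}(x,y).
\label{eq:main}
\end{equation}
\item[(ii)] There is $\kappa_0>0$, depending only on $d$ and $K_1$, such that if $\kappa<\kappa_0$, then eventually $h\langle b_x^\dagger b_y\rangle\le Ke^{-|x-y|}$ for all $L$ and all $x\ne y$.
\end{itemize}}

Let $\kappa_c(\lambda)$ be the infimum of those $\kappa$ for which $\liminf_L|\Lambda|^{-2}\sum_{x,y}G_\kappa(x,y)>0$.
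Let $T_c$ be the supremum of the temperatures at which $n_0>0$, with $T_c=0$ if there are none. Put
\[
I_d=\int_{[-\pi,\pi]^d}\frac{d^dp}{(2\pi)^d}\,\frac1{2\sum_i(1-\cos p_i)},\qquad I_3=0.2527\ldots
\]

\noindent\textbf{Corollary.} \emph{Let $d\ge3$.
\begin{itemize}
\item[(a)] If $\kappa>\kappa_c(\lambda)$, then eventually $n_0>0$. Moreover, for $\kappa>0$ we have $\liminf hn_0\ge M_1-I_d/\kappa$.
\item[(b)] Fix $t_B,t_F,U_{BB},U_{FF}$ and the chemical potentials. Then $T_c$ is finite for every $U_{BF}$, and
\begin{equation}
\frac1{I_d}\le\frac1{\kappa_c(\delta_1)}\le\liminf_{U_{BF}\to-\infty}\frac{U_{BB}T_c}{t_B|U_{BF}|}\le\limsup_{U_{BF}\to-\infty}\frac{U_{BB}T_c}{t_B|U_{BF}|}<\infty .
\label{eq:Tc}
\end{equation}
\end{itemize}}

Part (b) covers the parameter line of Ref.~\cite{YH}, on which $t_F=t_B$, $U_{BB}=10t_B$ and the chemical potentials vanish.
In three dimensions it gives $T_c\ge3.95\,t_B|U_{BF}|/U_{BB}$ for sufficiently strong attraction.

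\medskip\noindent\emph{Proof of the Corollary.}
The first assertion of (a) follows by summing Eq.~(\ref{eq:main}).
The infrared bound \cite{FSS} for the nearest-neighbor model (\ref{eq:static}) states that $\hat G_\kappa(p)\le[2\kappa\sum_i(1-\cos p_i)]^{-1}$ for $p\ne0$.
Ginibre monotonicity gives $G_\kappa(x,x)\ge M_1$.
The Fourier sum rule then yields $\liminf_L|\Lambda|^{-2}\sum_{x,y}G_\kappa(x,y)\ge M_1-I_d/\kappa$.
This proves the rest of (a), and also $\kappa_c(\delta_1)\le I_d$.

For (b), note that $\bar n\sim|U_{BF}|/U_{BB}$.
The choice $T=t_B\bar n/\kappa$ gives a sequence of type (B), so (a) proves the lower bound.

For the upper bound, let $\kappa_0$ be the constant for type (B) with $E\le1$, and take any sequence with $T\ge2t_B\bar n/\kappa_0$.
Pass to a subsequence.
If $\beta U_{BB}\bar n^2\to\infty$, the subsequence is of type (B) with $\kappa<\kappa_0$.
If $\beta U_{BB}\bar n^2$ stays bounded, choose $h=\sqrt{\beta U_{BB}}$ instead; the subsequence is then of type (A) with $\kappa=0$.
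In both cases $n_0=0$ eventually, by part (ii) of the Theorem.
The second choice of $h$ also applies to $T\to\infty$ at fixed $U_{BF}$, so $T_c$ is finite. $\square$

\medskip
We now prove the Theorem. Part (i) takes four steps. Throughout, $\bar\kappa=\kappa+1$.

\subsection{Separation of the static model}

Fix a large integer $A$.
Call $m$ hop times \emph{regular} if, for every $\tau$, the number of hops before $\tau$ differs from $m\tau$ by at most $A$.
We claim that
\begin{equation}
P_m(\text{regular})\ge\theta^m,\qquad\theta=(e\sqrt A)^{-2/A}.
\end{equation}
For $m\le A$ the probability is one.
For $m>A$, write $m=\sum_im_i$ with $1\le m_i\le A$ and at most $2m/A$ summands.
Divide $[0,1]$ into intervals of lengths $m_i/m$.
The times are regular if the $i$th interval contains exactly $m_i$ of them for every $i$.
By Stirling's bounds, this event has probability
\[
\frac{m!}{m^m}\prod_i\frac{m_i^{m_i}}{m_i!}\ge\prod_i\frac1{e\sqrt{m_i}}\ge\theta^m .
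\]
Note that $\theta\to1$ as $A\to\infty$. We assume $\theta\ge1/2$.

Let $Q_m$ be $P_m$ conditioned on regularity.
Then $P_m=\theta^mQ_m+P_m'$, where $P_m'\ge0$ has mass $1-\theta^m$.
We expand Eq.~(\ref{eq:Z}) in three stages.
\begin{enumerate}
\item On each directed bond, choose $\theta^mQ_m$ or $P_m'$. In the second case, mark the bond and its two endpoints.
\item For each $X$, choose $1$ or $\psi_X$. In the second case, mark all sites of $X$.
\item At a site that is still unmarked, all $4d$ incident directed bonds are regular, so $\max j_x\le8dA+2$. This also holds at the two source sites. The sum over $N_x$ gives $S(j_x)$, which we split into $\theta^{k_x+1}M_{k_x}$ and a remainder. The remainder is nonnegative by Lemma 2(c). If it is chosen, mark the site.
\end{enumerate}

Extract $\theta^{m_\ell}$ from every bond and $\theta^{k_x+1}$ from every site, and drop the common factor $\theta^{|\Lambda|}$.
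This replaces $\kappa_h$ by $\kappa'=\theta^2\kappa_h$ and leaves one extra factor $\theta$ in the propagator.

An unmarked site now has weight $M_{k_x}$, which does not depend on the hop times.
Together with the conservation law at that site, this weight equals $\int(\Phi_x^*)^{\rm in}\Phi_x^{\rm out}\,d\lambda(\Phi_x)$.
Let $B$ be the set of marked sites, and put $\mathcal H(V)=\kappa'\sum_{\langle xy\rangle\subset V}O_{xy}$.
Summing over the hops between unmarked sites gives
\begin{equation}
Z=\sum_BZ_B,\qquad Z_B=\int\prod_{x\notin B}d\lambda(\Phi_x)\;e^{\mathcal H(\Lambda\setminus B)}\prod_C\Gamma_C(\Phi).
\label{eq:ZB}
\end{equation}
The product runs over the connected components $C$ of $B$.
The factor $\Gamma_C$ collects all histories on the bonds that touch $C$.
It is a power series in $\Phi$ and $\Phi^*$ on the outer boundary $\partial C$, with nonnegative coefficients.
Such series are always integrated term by term.

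Reverse the times and directions of all hops that touch $C$.
This preserves $Q_m$, $P'_m$, $s$ and $\psi_X$, and it conjugates each monomial.
Hence conjugate monomials in $\Gamma_C$ have equal coefficients, and $\Gamma_C$ is a sum of members of $\mathcal C$.

For the propagator, we discard the terms in which $x$ or $y$ is marked:
\begin{equation}
hZ\langle b_x^\dagger b_y\rangle\ge\theta\sum_{B\not\ni x,y}Z_B[\Phi_x^*\Phi_y].
\label{eq:num}
\end{equation}
The bracket denotes an insertion into the integral in Eq.~(\ref{eq:ZB}).

\subsection{Sparseness of the marked sites}

Fix $0<p<1/6$.
Sample $B$ with probability $Z_B/Z$, and enlarge it by adding every other site independently with probability $p$.
The enlarged set $Y$ has law
\begin{equation}
\pi(Y)=p^{|Y|}(1-p)^{|\Lambda|-|Y|}\,\frac{\mathcal Z(Y)}Z,\qquad\mathcal Z(Y)=\sum_{B\subset Y}p^{-|B|}Z_B .
\end{equation}

\noindent\textbf{Lemma 3.}
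\emph{If $A$ is large enough, then eventually $\mathcal Z(Y\cup\{x\})\le3\mathcal Z(Y)$ for all $Y$ and $x$.}

\medskip\noindent\emph{Proof.}
Choose $R\ge1$ with $\lambda([0,R])\ge1/2$, and split $\lambda=\lambda_<+\lambda_>$ at $\rho=R$.
In each term of $\mathcal Z(Y)$, let $D$ consist of $B$ together with the unmarked sites that carry $\lambda_>$.

For a component $C$ of $D$, sum over everything inside $C$ and on the bonds that touch it.
This includes the choice of $B\cap C\subset Y$, with its factor $p^{-|B\cap C|}$.
The result is a series $\hat\Gamma_C^Y$ in the fields on $\partial C$, all of which obey $\rho\le R$.
As before, it has nonnegative coefficients and is real.
Define
\[
\Gamma_C^0=\int\prod_{x\in C}d\lambda_<(\Phi_x)\exp\Big(\kappa'\!\!\sum_{\langle xy\rangle\text{ touching }C}\!\!O_{xy}\Big),\qquad w_C^Y=\hat\Gamma_C^Y/\Gamma_C^0 .
\]
Distinct components of $D$ are not adjacent, so
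\begin{equation}
\mathcal Z(Y)=\int\prod_{x\in\Lambda}d\lambda_<(\Phi_x)\;e^{\mathcal H(\Lambda)}\,\Xi^Y_\Lambda,\qquad
\Xi^Y_V=\sum_{D\subset V}\ \prod_{C\text{ component of }D}w_C^Y .
\label{eq:Xi}
\end{equation}

We next bound $w_C^Y$. Clearly $\Gamma_C^0\ge(e^{-4d\bar\kappa R}/2)^{|C|}$.
To bound $\hat\Gamma_C^Y$, replace each boundary field by $\sqrt R$ and treat the other factors as follows.
\begin{itemize}
\item A marked bond has mass $\theta^{-m}-1\le(1-\theta)4^m$. Assign $\sqrt{1-\theta}$ to each endpoint. The sum over the two choices for a directed bond is then at most $2\cdot4^m$.
\item A chosen set has $\psi_X\le4\xi^{|X|}$. Assign $\sqrt\xi$ to each of its sites. The remaining sum over collections of sets is at most $\prod_{X\subset C}(1+4\xi^{|X|/2})\le e^{|C|}$ for small $\xi$.
\item A site marked in stage 1 or 2 now contributes at most $p^{-1}2^{k+1}\bar S_k$, times its small factor. A site marked in stage 3 contributes at most $p^{-1}2^{k+1}\Delta_k$, where $\Delta_k=\sup_j(S(j)-\theta^{k+1}M_k)_+$ over paths with $k$ upward steps. An unmarked site of $C$ contributes $\int\rho^kd\lambda_>$.
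\end{itemize}

After making these bounds, drop the conservation laws.
Assign each hop that ends in $C$ to its target, and each hop that leaves $C$ to its origin.
The sum over $m$ then factorizes over the sites of $C$.
At one site, $k$ incoming hops have total weight at most $(8d\bar\kappa\sqrt R)^k/k!$, and the hops leaving $C$ give at most $e^{2d\bar\kappa\sqrt R}$.
Hence $|w_C^Y|\le\delta^{|C|}$, where
\begin{equation}
\delta=Ke^{KR}\sum_{k\ge0}\frac{(K\sqrt R)^k}{k!}\Big\{\int\rho^kd\lambda_>+\frac{2^{k+1}}p\Big[\big(\sqrt{1-\theta}+\sqrt\xi\big)\bar S_k+\Delta_k\Big]\Big\}.
\label{eq:delta}
\end{equation}
The constant $K$ does not depend on $R$, $p$ or $A$.

Put $\delta_0=2^{-2d-1}/(6de)$.
Since $\int e^{c\rho^2}d\lambda<\infty$, the first term of Eq.~(\ref{eq:delta}) obeys
\[
Ke^{KR}\int_{\rho>R}e^{K\sqrt R\,\rho}\,d\lambda\le K'e^{K'R-cR^2/2},
\]
with $K'$ independent of $R$. Fix $R$ so that this is at most $\delta_0/2$.

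For small $h$, the remaining series is dominated by a fixed summable one, because $\Delta_k\le\bar S_k$ and $k^k/k!\le e^k$.
Along the sequence $\xi\to0$, and Lemma 2(b) gives $\Delta_k\to(1-\theta^{k+1})M_k$.
By dominated convergence, the limit superior of this series tends to zero as $\theta\to1$.
For large $A$ we therefore have $\delta\le\delta_0$ eventually.

A standard induction \cite{Dobrushin} on $|V|$ now gives $\Xi_V^Y>0$ and
\begin{equation}
\tfrac12\le\Xi^Y_{V\cup\{x\}}/\Xi^Y_V\le\tfrac32 .
\label{eq:ratio}
\end{equation}
Indeed, for $x\notin V$,
\[
\Xi^Y_{V\cup\{x\}}-\Xi^Y_V=\sum_{x\in C\subset V\cup\{x\}}w_C^Y\;\Xi^Y_{V\setminus(C\cup\partial C)} .
\]
By the induction hypothesis, the last factor is at most $2^{(2d+1)|C|}\Xi_V^Y$.
There are at most $(2de)^n$ connected sets of size $n$ that contain $x$.
The modulus of the sum is thus at most $\Xi_V^Y\sum_{n\ge1}3^{-n}=\Xi_V^Y/2$.

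Adding $x$ to $Y$ changes only those $w_C^Y$ with $x\in C$, so it leaves $\Xi^Y_{\Lambda\setminus\{x\}}$ unchanged.
Equation~(\ref{eq:ratio}) then gives $\Xi_\Lambda^{Y\cup\{x\}}\le3\,\Xi_\Lambda^Y$ pointwise, and Eq.~(\ref{eq:Xi}) completes the proof. $\square$

\medskip
By Lemma 3, a site belongs to $Y$ with probability at most $3p$, conditionally on the status of all other sites.
Revealing the sites one at a time couples $Y$ to a subset of an independent site percolation of density $3p$.

\subsection{Removal of the quantum corrections}

For fixed $Y$, integrate out the unmarked fields in $Y$. This gives
\[
\mathcal Z(Y)=\int\prod_{x\notin Y}d\lambda(\Phi_x)\;e^{\mathcal H(\Lambda\setminus Y)}\,\mathcal F_Y(\Phi),
\]
where $\mathcal F_Y$ is again a sum of members of $\mathcal C$.
Let $G^Y(x,y)$ be the static propagator at coupling $\kappa'$ with all bonds touching $Y$ deleted.
For $x,y\notin Y$, apply Ginibre's inequality to ${\rm Re}\,\Phi_x^*\Phi_y$ and each term of $\mathcal F_Y$. We obtain
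\[
\sum_{B\subset Y}p^{-|B|}Z_B[\Phi_x^*\Phi_y]\ge G^Y(x,y)\,\mathcal Z(Y).
\]

Insert $1=\sum_{Y\supset B}p^{|Y\setminus B|}(1-p)^{|\Lambda\setminus Y|}$ into Eq.~(\ref{eq:num}), and discard the sets $Y$ that contain $x$ or $y$.
For those sets $G^Y(x,y)=0$. Therefore
\begin{equation}
h\langle b_x^\dagger b_y\rangle\ge\theta\sum_Y\pi(Y)\,G^Y(x,y).
\end{equation}

Since $G^Y$ decreases with $Y$, we may replace $\pi$ by the independent percolation of density $3p$.
To realize this percolation, select each half-bond independently with probability $(3p)^{1/(2d)}$, and remove a site when all its $2d$ half-bonds are selected.
Deleting every bond that has a selected half can only lower the propagator further.
These deletions are independent and have probability $q\le2(3p)^{1/(2d)}$.

Let $\mathcal G(J,q)$ be the average static propagator between $x$ and $y$ when each bond has coupling $0$ with probability $q$, and coupling $J$ otherwise.
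We have shown that
\begin{equation}
h\langle b_x^\dagger b_y\rangle\ge\theta\,\mathcal G(\kappa',q).
\label{eq:diluted}
\end{equation}

\subsection{Removal of the dilution}

Consider the static model with couplings $0\le J_b\le\bar\kappa$, partition function $Z_{\rm s}$ and propagator $G=\langle O\rangle$, where $O={\rm Re}\,\Phi_x^*\Phi_y$.
With primes denoting a second copy of the fields,
\[
Z_{\rm s}^2\,\partial_{J_b}G=\frac12\int(O-O')(O_b-O_b')\,e^{\sum_{b'}J_{b'}(O_{b'}+O_{b'}')}\prod d\lambda\,d\lambda' .
\]
By Eq.~(\ref{eq:ginibre}), this has nonnegative Taylor coefficients in the couplings.
In particular, it is nondecreasing in $J_b$.

We also need a bound on $\langle\rho_x\rangle$.
By monotonicity, it suffices to consider $J\equiv\bar\kappa$.
There, translation invariance, Jensen's inequality, $Z_{\rm s}\ge1$ and $O_{xy}\le\rho_x+\rho_y$ give
\[
\langle\rho_x\rangle\le\frac1{|\Lambda|}\log\big\langle e^{\sum_y\rho_y}\big\rangle\le\rho_*:=\log\int e^{(1+2d\bar\kappa)\rho}\,d\lambda .
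\]
It follows that $0\le\partial_{J_b}\log Z_{\rm s}\le2\rho_*$.
Combining the two facts, we find for $0\le J'\le J\le\bar\kappa$ that
\[
\partial_{J_b}G\big|_{J_b=J'}\le e^{4\bar\kappa\rho_*}\,\partial_{J_b}G\big|_{J_b=J}.
\]

Integrate over $J'\in[0,J]$, average over the other bonds, and sum over $b$. For $q\le1/2$ this gives
\[
-\partial_q\mathcal G=\sum_b\mathbb E\big[G|_{J_b=J}-G|_{J_b=0}\big]\le\frac{\bar\kappa e^{4\bar\kappa\rho_*}}{1-q}\,\partial_J\mathcal G\le K_2\,\partial_J\mathcal G,\qquad K_2=2\bar\kappa e^{4\bar\kappa\rho_*}.
\]
Integration along a line of slope $K_2$ then yields, whenever $K_2q\le\kappa'$,
\begin{equation}
\mathcal G(\kappa',q)\ge G_{\kappa'-K_2q}(x,y).
\label{eq:AG}
\end{equation}

Given $\epsilon$, first choose $p$ so that $q\le1/2$ and $K_2q\le\epsilon/2$.
Then choose $A$ so large that Lemma 3 applies, $\theta\ge1-\epsilon$ and $\theta^2\kappa>\kappa-\epsilon/2$.
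Equations~(\ref{eq:diluted}) and (\ref{eq:AG}) prove part (i) of the Theorem. $\square$

\subsection{The normal phase}

To prove part (ii), return to Eq.~(\ref{eq:Z}) and expand only $\prod_X(1+\psi_X)$.
Join two sites if a boson hops between them or if they lie in a common chosen set $X$.
By number conservation, every term of the propagator has $x$ and $y$ in the same cluster $C$.

Let $Z(\Lambda\setminus C)$ be the total weight of the configurations on the complement of $C$.
Keeping only those terms of $Z$ in which the sites of $C$ are isolated gives
\[
Z\ge S(0)^{|C|}Z(\Lambda\setminus C)\ge2^{-|C|}Z(\Lambda\setminus C),
\]
where the last inequality holds eventually by Lemma 2(b).

Every site of $C$ other than $x$ either receives a hop or lies in a chosen set.
Bound $\psi_X$ as in Lemma 3, and assign each hop to its target.
For $\kappa_h\le1$ and small $h$, the site $x$ contributes at most $e\sum_k(2d\kappa_h)^k\bar S_{k+1}/k!\le K$.
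Each other site contributes at most
\[
e\sqrt\xi\,\bar S_0+e\sum_{k\ge1}\frac{(2d\kappa_h)^k}{k!}\bar S_k\le K(\kappa_h+\sqrt\xi).
\]
Here $K$ depends only on $d$ and $K_1$. Summing over the connected sets $C$, we get
\[
h\langle b_x^\dagger b_y\rangle\le K\sum_{n>|x-y|}(4de)^n\big[K(\kappa_h+\sqrt\xi)\big]^{n-1}.
\]
This is at most a constant times $e^{-|x-y|}$ when $\kappa_h$ and $\xi$ are small. $\square$

\subsection{Dependence on the coupling in the static model}

Write $g_0=\beta U_{BF}/h$ and $a_0=\beta(\mu_B+U_{BB})/h$.
In case (A) with $g_0\le0$, the derivative of $\log F$ with respect to $|g_0|$ at fixed $a_0$ is $\rho$ times the mean fermion number of an isolated site.
This function is nonnegative and nondecreasing in $\rho$, so it belongs to $\mathcal C$.
Hence $G_\kappa$ increases with the attraction.
The region $\kappa>\kappa_c(\lambda)$, in which the quantum mixture is proved to condense, can only grow as the attraction increases.

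A comparison also holds for the zero-frequency model at arbitrary $\beta t_F$, the regime simulated in Ref.~\cite{YH}.
In continuous time, that model has the weight
\[
\exp\Big[\kappa\sum_{\langle xy\rangle}O_{xy}-\sum_x(u\rho_x^2-a_0\rho_x)\Big]\,{\rm Tr}\,e^{-\beta H_F-g_0\sum_x\rho_xf_x}.
\]
Let $G^{\rm mix}$ be its propagator.
Let $G^{(a')}$ be the propagator without fermions and with $a_0$ replaced by $a'$.

\medskip\noindent\textbf{Proposition.}
\emph{For all parameters and all $L$, $x$, $y$,
\begin{equation}
G^{(a_-)}(x,y)\le G^{\rm mix}(x,y)\le G^{(a_+)}(x,y),
\end{equation}
where $a_-$ and $a_+$ are the smaller and the larger of $a_0$ and $a_0-2g_0$.}

\medskip\noindent\emph{Proof.}
Given the moduli, the phases form an XY model with couplings $2\kappa\sqrt{\rho_x\rho_y}$.
By Ginibre's inequality, the conditional expectation of $\Phi_x^*\Phi_y$ increases with every modulus.
The same inequality shows that the logarithm of the conditional partition function has nonnegative mixed derivatives in the moduli at distinct sites.
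Without fermions, the law of the moduli therefore satisfies the FKG lattice condition, and increasing functions are positively correlated \cite{FKG}.

The logarithmic derivative of the fermion trace with respect to $\rho_x$ is $-g_0\langle f_x\rangle$, which lies between $0$ and $-2g_0$.
The law of the moduli in the mixture thus has an increasing density relative to the model with $a_-$, and a decreasing density relative to the model with $a_+$.
Both inequalities follow. $\square$

\medskip
This is a rigorous form of the effective chemical potential argument of Ref.~\cite{YH}.
In the zero-frequency model, attractive fermions never reduce the boson propagator below its value at $U_{BF}=0$, and repulsive fermions never raise it.

\section{Summary}

We have proved Bose-Einstein condensation for the Bose-Fermi Hubbard model in three or more dimensions at large boson filling.
The result holds in the thermodynamic limit and in continuous time, with all Matsubara modes and a bare fermion-fermion interaction included.
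Near the classical-field limit, the zero-frequency model bounds the quantum propagator from below at all distances, up to an arbitrarily small loss in amplitude and hopping.
Strong boson-fermion attraction produces a transition temperature proportional to $|U_{BF}|$.

The following points are not settled here.
(i) There is no matching upper comparison, so we have not shown that the quantum phase boundary converges to the static one.
(ii) The quantum theorem needs small $\beta t_F$, and so it excludes degenerate fermions and the ground state.
(iii) The thresholds in $h$ and $\beta t_F$ have not been evaluated, and we make no claim for the quantum model near unit filling.
(iv) Pair superfluidity of the fermions, induced by the bosons, lies outside the temperature range treated here.

\begin{thebibliography}{99}

\bibitem{Gunter} K. G\"unter, T. St\"oferle, H. Moritz, M. K\"ohl, and T. Esslinger, Phys. Rev. Lett. {\bf 96}, 180402 (2006).

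\bibitem{Best} T. Best {\it et al.}, Phys. Rev. Lett. {\bf 102}, 030408 (2009).

\bibitem{Sugawa} S. Sugawa {\it et al.}, Nature Physics {\bf 7}, 642 (2011).

\bibitem{Rubenstein} B. M. Rubenstein, S. Zhang, and D. R. Reichman, {\it Finite-temperature auxiliary-field quantum Monte Carlo for Bose-Fermi mixtures}, arXiv:1209.0186.

\bibitem{Anders} P. Anders, P. Werner, M. Troyer, M. Sigrist, and L. Pollet, {\it From the Cooper problem to canted supersolids in Bose-Fermi mixtures}, arXiv:1203.6359.

\bibitem{Bukov} M. Bukov and L. Pollet, {\it Mean-field phase diagram of the Bose-Fermi Hubbard model}, arXiv:1311.7148.

\bibitem{YH} A. Yamamoto and T. Hatsuda, {\it Quantum Monte Carlo simulation of three-dimensional Bose-Fermi mixtures}, arXiv:1209.1954.

\bibitem{DLS} F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. {\bf 18}, 335 (1978).

\bibitem{KLS} T. Kennedy, E. H. Lieb, and B. S. Shastry, Phys. Rev. Lett. {\bf 61}, 2582 (1988).

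\bibitem{OpenAI} OpenAI, {\it Bose-Einstein condensation at positive temperature in the dilute hard-sphere gas}, preprint, github.com/openai/math (2026).

\bibitem{FKSS} J. Fr\"ohlich, A. Knowles, B. Schlein, and V. Sohinger, {\it Interacting loop ensembles and Bose gases}, arXiv:2012.05110.

\bibitem{Ginibre} J. Ginibre, Commun. Math. Phys. {\bf 16}, 310 (1970).

\bibitem{ES} R. G. Edwards and A. D. Sokal, Phys. Rev. D {\bf 38}, 2009 (1988).

\bibitem{LSS} T. M. Liggett, R. H. Schonmann, and A. M. Stacey, Ann. Probab. {\bf 25}, 71 (1997).

\bibitem{AG} M. Aizenman and G. Grimmett, J. Stat. Phys. {\bf 63}, 817 (1991).

\bibitem{DG} P. Dario and C. Garban, {\it Phase transitions for the XY model in non-uniformly elliptic and Poisson-Voronoi environments}, arXiv:2311.16546.

\bibitem{Pei} Y. R. Pei, {\it Correlation comparisons and critical curves for disordered XY models}, arXiv:2609.14201.

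\bibitem{KP} R. Koteck\'y and D. Preiss, Commun. Math. Phys. {\bf 103}, 491 (1986).

\bibitem{FSS} J. Fr\"ohlich, B. Simon, and T. Spencer, Commun. Math. Phys. {\bf 50}, 79 (1976).

\bibitem{Dobrushin} R. L. Dobrushin, Amer. Math. Soc. Transl. Ser. 2, {\bf 177}, 59 (1996).

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn, and J. Ginibre, Commun. Math. Phys. {\bf 22}, 89 (1971); for continuous variables, C. J. Preston, {\it ibid.} {\bf 36}, 233 (1974).

\end{thebibliography}
\end{document}
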